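\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\gm}{\mathbb G_m}\newcommand{\one}{\mathbf 1}
\newcommand{\SH}{\mathrm{SH}}\newcommand{\et}{\mathrm{et}}
\newcommand{\Map}{\operatorname{Map}}\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Oi}{\Omega^\infty}\newcommand{\Si}{\Sigma^\infty}
\newcommand{\tM}{\widetilde M}\newcommand{\tX}{\widetilde X}\newcommand{\tY}{\widetilde Y}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Exotic maps between quadrics over the integers}
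\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For all even $n$ and odd $m$, we determine which elements of $\pi_n(S^m)$ are represented by a morphism of split quadrics $Q_n\to Q_m$ defined over $\Z$. They are the classes that are killed by an explicit integer and have a continuous representative commuting with complex conjugation. For odd $n$ the same criterion holds over $\Z[1/2]$. We also show that every homotopy class of maps from a sphere to an odd-dimensional sphere is defined over a ring of cyclotomic integers.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper continues the study by Fasel and Hornslien \cite{FH} of integral polynomial representatives for elements of the homotopy groups of spheres. Consider the split affine quadrics
\[
Q_{2r-1}\colon\ \sum_{i=1}^r x_iy_i=1,\qquad Q_{2r}\colon\ \sum_{i=1}^r x_iy_i=z(1-z).
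\]
The manifold $Q_n(\CC)$ has the homotopy type of $S^n$. Given a subring $R\subset\CC$, we say that $\alpha\in\pi_n(S^m)$ is \emph{defined over $R$} if it is the class of a morphism of $R$-schemes $Q_n\to Q_m$.

Wood \cite{Wood} asked whether every class is defined over $\CC$. Turiel \cite{Tur} treated the first two stems, and Asok, Fasel and Hopkins \cite{AFH20} produced further classes by weight shifting. The main result of \cite{FH} is that the generator of $\pi_4(S^3)$ is defined over $\Z$, by either of two explicit \emph{exotic Hopf maps} $Q_4\to Q_3$. Since then, Asok, Bachmann and Hopkins \cite[Theorem 3]{ABH26} have answered Wood's question affirmatively, outlining a proof that rests on the Wilson space hypothesis. Their theorem concerns complex coefficients.

Here we settle the integral question in all stems for maps of the same parity as the exotic Hopf maps, that is, from an even quadric to an odd one. Put $N_0=0$ and, for $t\geq1$,
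\[
N_t=2^{\,2+v_2(t)}\prod_{\ell\text{ odd prime},\ (\ell-1)\mid t}\ell^{\,1+v_\ell(t)}.
\]
Thus $N_t=4$ for odd $t$, while $N_2=24$, $N_4=240$ and $N_6=504$.

\begin{thmintro}\label{main}
Let $m\geq3$ be odd, let $n>m$ and put $t=\lceil n/2\rceil-\lceil m/2\rceil$. Let $\alpha\in\pi_n(S^m)$, and suppose that $n$ is even or that $\alpha$ has odd order. The following are equivalent.
\begin{enumerate}
\item[(i)] The class $\alpha$ is defined over $\Z$.
\item[(ii)] The class $\alpha$ is defined over $\Q$.
\item[(iii)] We have $N_t\alpha=0$, and $\alpha$ is represented by a continuous map $Q_n(\CC)\to Q_m(\CC)$ that commutes with complex conjugation.
\end{enumerate}
In the remaining case, the same statement holds with $\Z[1/2]$ in place of $\Z$.
\end{thmintro}

Condition (iii) is purely topological, and for classes of odd order it reduces to $N_t\alpha=0$. For the suspended Hopf map it is immediate, which recovers the existence statement of \cite{FH}. Other examples are given in Section \ref{sec:examples}. Adjoining roots of unity removes both obstructions in (iii), and still no denominators are needed.

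\begin{thmintro}\label{cyclo}
Let $m\geq3$ be odd and $n>m$. Every $\alpha\in\pi_n(S^m)$ is defined over $\Z[\zeta]$ for some root of unity $\zeta$. If $n$ is even and $\alpha$ has order $d$, one can take $\zeta$ of order $4d$.
\end{thmintro}

We do not know whether inverting $2$ is ever necessary in the last sentence of Theorem \ref{main}, and we do not treat even $m$. Unlike the constructions of \cite{FH}, our proofs give no formulas.

In Section \ref{sec:tower} we resolve $Q_m$ by motivic Eilenberg--Mac Lane spaces $K(A(q),a)$ and prove that $a\leq 2q-2$ above the bottom layer. The tower is modelled on the cellular towers of \cite{ABH23}. The bound takes the place of the Wilson space hypothesis, which we do not use. It comes from the smoothness of framed Hilbert schemes; the relevance of such schemes to that hypothesis was pointed out in \cite{BEH}. In Section \ref{sec:fields} we compare motivic maps with \'etale and equivariant ones layer by layer. This follows the pattern of the stable comparisons in \cite{Lev14,HO} and of the unstable one in \cite{ABH26}. The Galois action that produces $N_t$ goes back to Sullivan \cite{Sul}.

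In Section \ref{sec:integers} we remove the denominators. At a prime $p$ we construct a second map in characteristic $p$, lift it to a neighborhood of the special fiber, and glue it to the rational map along a punctured tube (compare \cite{Lev07}). The \'etale classes control the gluing away from $p$. At $p$, the bound $a\leq2q-2$ and a theorem of Bloch and Kato show that there is no obstruction when $n$ is even. We also use the Dwyer--Friedlander model of $\Z[1/2]$ \cite{DF}, which was applied to stable motivic homotopy theory in \cite{BO}.

\subsection*{Conventions}
We write $S^{a,q}=S^{a-q}\wedge\gm^{\wedge q}$. Throughout,
\[
X=Q_m,\quad m=2r-1\geq3,\quad n>m,\quad w=\lceil n/2\rceil,\quad j=n-w\geq2 .
\]
Then $X\simeq S^{m,r}$ and $Q_n\simeq S^{n,w}$ over $\Z$ \cite{ADF}. For a pointed motivic space $Z$, let $\pi(Z,R)$ be the abelian group of pointed homotopy classes $Q_n\to Z$ over $R$. If $R$ is a perfect field or a Dedekind ring with perfect residue fields, every element of $\pi(X,R)$ is freely homotopic to a morphism of schemes \cite[Theorem 4.2.1]{AHW}. Elementary matrices allow us to make that morphism pointed. Over a field, free and pointed classes agree, because $X$ is a group or is $\A^1$-simply connected.

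\section{A tower for odd quadrics}\label{sec:tower}

\subsection{Recollections}
In this section $k$ is a perfect field. If $k$ has characteristic $p>0$, all spaces, spectra and motives are localized away from $p$ (see \cite{AFH22}), and $\ell$ denotes a prime other than $p$. We write $O(c,q)$ for the weak cellular class $O(S^{c+q,q})$ of \cite{ABH23}, and $\SH(c,q)$ for $\Sigma^{c+q,q}\SH(k)^{\mathrm{veff}}$. We put
\[
DZ=\fib(Z\to\Oi\Si Z),
\]
and we use the following results.
\begin{enumerate}
\item[(R1)] \cite{ABH23} Let $c\geq1$. Spaces in $O(c,q)$ are $(c-1)$-connected. The class is closed under colimits and under cofiber and fiber extensions, and $\Omega O(c+1,q)\subset O(c,q)$. The functors $\Si$ and $\Oi$ carry $O(c,q)$ and $\SH(c,q)$ into one another. If $c,q\geq2$ and $Z\in O(c,q)$, then $DZ\in O(\min(2c-1,c+q-1),2q)$.
\item[(R2)] The effective cover $f_{q+1}$ carries $\SH(c,q)$ into $\SH(c,q+1)$ \cite{Bac17}. We have $s_0\one=H\Z$, so that slices are motives, and $s_q\one=\bigoplus_i\mathrm{Ext}^{i,2q}(q)[2q-i]$, where $\mathrm{Ext}$ is the Adams--Novikov $E_2$-term \cite[Theorem 2.12]{RSO}. For $q>0$ these groups are finite and vanish unless $1\leq i\leq q$. For odd $q$ they are $2$-groups.
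\item[(R3)] With coefficients in $\Q$ or $\F_\ell$, the motive of $K(\Z(q),2q)$ is a sum of shifted Tate twists \cite[Corollary 3.28]{Voe10}, \cite[\S3.2]{HKO}.
\item[(R4)] For $U$ smooth and quasi-projective, $\Oi\Si U_+$ is the group completion of a commutative monoid $H_U$ which is motivically equivalent to a smooth ind-scheme. This ind-scheme classifies framed finite subschemes of $\A^\infty$ with a map to $U$ \cite[\S5.1]{EHK}. When $U$ is a point, the group completion is obtained by inverting the hyperbolic element \cite[Theorem 1.4 and \S4]{BEH}.
\item[(R5)] Let $E$ be a bounded below spectrum over a field $K$. The slice tower of $E$ converges on the bigraded homotopy groups of $E/(\ell,\rho)$ if $K$ has finite virtual cohomological dimension, and on those of $E/\ell$ if $K$ has finite cohomological dimension \cite[\S5]{BEO}.
\end{enumerate}

\subsection{Tate spaces}
For a complex $C$ of abelian groups, write $C(q)=C\otimes\Z(q)$. The functor $C\mapsto C(q)$ is fully faithful and preserves colimits, and membership in its image can be tested rationally and modulo each $\ell$. We call an effective motive \emph{Tate} if, for all $q$, its $q$-th slice has the form $C_q(q)$. We say that it has \emph{level $\leq c$} if it is Tate and
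\[
H_a(C_q/\ell)=0\quad\text{for all $q$, all $\ell$ and all }a>2q+c.
\]
Levels add under tensor products and do not change under field extensions. We apply the same words to a pointed space $Z$ or a spectrum $E$ through the reduced motive $\tM(Z)$ or the motive $M(E)$.

\begin{lem}\label{fibrations}
Let $F\to E\to B$ be a fiber sequence with $F,E\in O(1,1)$ and $B\in O(2,1)$, and let $c\leq0$.
\begin{enumerate}
\item[(a)] The space $B$ is Tate if and only if $\Omega B$ is. If $B$ has level $\leq c$, then $\Omega B$ has level $\leq c-1$.
\item[(b)] If $B$ is Tate, then $F$ is Tate if and only if $E$ is. If $B$ has level $\leq c$, then $F$ has level $\leq c$ if and only if $E$ does, and in that case so does the cofiber of $F\to E$.
\item[(c)] If the three spaces lie in $O(2,q)$ with $q\geq1$, then $s_q\Si$ turns the sequence into a cofiber sequence.
\end{enumerate}
Parts (a) and (b) also hold for a single prime $\ell$ and for weights below a given bound.
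\end{lem}

\begin{proof}
Put $G=\Omega B$, so that $E$ is the homotopy quotient of $F$ by $G$. The bar construction filters the cofiber of $\tM(F)\to\tM(E)$ with quotients
\[
M(F)\otimes\tM(G)^{\otimes h}[h],\qquad h\geq1 .
\]
Since $\tM(G)$ is $1$-effective, the $q$-th slice of this cofiber involves finitely many $h$, and only slices of $M(F)$ of weight $<q$. For $h\geq2$ it involves only slices of $\tM(G)$ of weight $<q$. If $\tM(G)$ has level $\leq c-1$ and $M(F)$ has level $\leq0$ in the weights involved, the $h$-th quotient has level $\leq hc\leq c$. Induction on $q$ now gives (a), taking $F=*$ and $E=B$, and then (b). In (c), only the summand $\tM(G)[1]$ contributes to the $q$-th slice, and it also gives the $q$-th slice of $B$. Finally $s_q\Si=s_q\tM$ on $O(2,q)$ by (R2).
\end{proof}

\begin{lem}\label{tate}
Let $E\in\SH(2,2)$ be Tate. Then the motives $s_qE$ are Tate, and of level $\leq c$ if $E$ is. Moreover $\Oi E$ is Tate.
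\end{lem}

\begin{proof}
The filtration of $E$ by the spectra $f_h\one\wedge E$ shows that $s_qE$ is an iterated extension of the motives
\begin{equation}\label{eq:slices}
s_h\one\otimes s_{q-h}M(E),\qquad 0\leq h\leq q.
\end{equation}
Each $s_h\one$ has level $\leq0$ by (R2), which proves the first assertion.

By (R3) and Lemma \ref{fibrations}(a), $K(\Z(q),a)$ is Tate for $a>q\geq2$. Lemma \ref{fibrations}(b), finite products and filtered colimits extend this to $K(A(q),a)$ for any $A$, hence to $\Oi s_qE$, and hence to $\Oi(E/f_qE)$. The fiber $\Oi f_qE$ does not affect the slices of weight $<q$, and $q$ is arbitrary.
\end{proof}

\subsection{Infinite loop spaces}
Eilenberg--Mac Lane spaces do not in general have level $\leq0$, so the next statement needs a geometric input.

\begin{lem}\label{smooth}
For $q\geq2$, the space $\Oi\Si S^{2q,q}$ has level $\leq0$.
\end{lem}

\begin{proof}
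We may assume $k$ algebraically closed. Let $U=(\mathbb P^1)^q$, pointed at $(1,\dots,1)$. Our space is a retract of $\Oi\Si U_+$. Let $H'_U$ be the monoid in motivic spaces obtained from $H_U$ by inverting the hyperbolic element. Its retract $H'_{\mathrm{pt}}$ is a group by (R4), so $H'_U\simeq H'_{\mathrm{pt}}\times H''$. Now $U$ is covered by affine spaces containing the base point. Any map to $U$ from a finite scheme over a field is therefore naively homotopic to the constant map. Thus $\pi_0H''$ is trivial on fields, and $H''$ is connected \cite[Lemma 6.1.3]{Mor}. It follows that $H'_U=\Oi\Si U_+$. The motive of $H'_U$ is a telescope of copies of $M(H_U)$. So the reduced motive $M$ of our space, with $\F_\ell$-coefficients, is obtained from motives of smooth schemes by filtered colimits and retracts.

By Lemma \ref{tate}, $M$ is Tate. Suppose that $s_bM$ has a summand $\F_\ell(b)[a]$ with $a>2b$, and take $b$ minimal. The lower slices have no cohomology of weight $b$ in degrees $>2b$. Hence the projection to this summand extends to a nonzero map
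\[
x\colon M/f_{b+1}M\to\F_\ell(b)[a].
\]
Smooth schemes have no cohomology in bidegree $(a,b)$, and $f_{b+1}$ commutes with colimits. So $x$ vanishes on every compact motive mapping to $M/f_{b+1}M$. But $M/f_{b+1}M$ is a filtered colimit of finite iterated extensions of shifted Tate twists. Their cohomology groups are finite, since $k$ is algebraically closed. There are therefore no higher inverse limits, and $x=0$, a contradiction.
\end{proof}

\begin{prop}\label{loops}
If $E\in\SH(2,2)$ has level $\leq c$, where $c\leq0$, then so does $\Oi E$.
\end{prop}

\begin{proof}
By Lemma \ref{fibrations}(a) we may suspend $E$ and assume $c=0$. We take $k$ algebraically closed, fix $\ell$ and an integer $b$, and consider only weights $\leq b$ modulo $\ell$. Let $\Delta(E)$ be the set of pairs $(a,q)$ with $q\leq b$ such that $\F_\ell(q)[a]$ occurs in $s_qM(E)/\ell$. These pairs satisfy $q+2\leq a\leq2q$, so we can argue by induction on their number. We may replace $E$ by $E/f_{b+1}E$. If $\Delta(E)$ is empty, then $E/\ell=0$ by \eqref{eq:slices}, and $\Oi E$ is acyclic modulo $\ell$.

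Otherwise choose $(a,q)\in\Delta(E)$ with $a$ minimal, and write $s_hE=C_h(h)$. By \eqref{eq:slices} and (R2), every $C_h/\ell$ is $a$-connective, and $H_a(C_q/\ell)$ is the multiplicity space of $\F_\ell(q)[a]$ in $s_qM(E)/\ell$. Let $S'$ be the fiber of the map of spectra $S^{a,q}\to S^{a,q}[1/\ell]$. The spectrum of maps from $S'$ to $C_h(h)$ is $(C_h)^\wedge_\ell[-a]$ for $h\geq q$ and zero for $h<q$. All these spectra are connective, so $[S',E]\to H_a(C_q/\ell)$ is onto. Lifting a basis gives a cofiber sequence
\[
\textstyle\bigoplus S'\to E\to E',\qquad E'\in\SH(2,2),\quad \Delta(E')=\Delta(E)\smallsetminus\{(a,q)\}.
\]
Modulo $\ell$, the space $\Oi S'$ has the motive of $\Omega^{2q-a}\Oi\Si S^{2q,q}$. By Lemmas \ref{smooth} and \ref{fibrations}(a) it has level $\leq0$ at $\ell$, and so does $\Oi\bigoplus S'$. We conclude by the induction hypothesis and Lemma \ref{fibrations}(b).
\end{proof}

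\subsection{Construction of the tower}
For $Z\in O(2,2)$, put $F_1Z=Z$ and define, for $q\geq2$,
\[
E_qZ=s_q\Si F_{q-1}Z,\qquad F_qZ=\fib(F_{q-1}Z\to\Oi E_qZ).
\]
The space $F_qZ$ maps to $\Oi f_{q+1}\Si F_{q-1}Z$ with fiber $DF_{q-1}Z$. By induction it lies in $O(2,q+1)$, so the definition makes sense.

\begin{prop}\label{general}
Let $Z\in O(2,2)$.
\begin{enumerate}
\item[(a)] There are compatible maps $Z\to Y_q$ with fibers $F_qZ$, where $Y_1=*$ and $Y_q$ is the fiber of a map $Y_{q-1}\to\Oi\Sigma E_qZ$.
\item[(b)] The functor $E_q$ turns fiber sequences in $O(2,2)$ into cofiber sequences, and $E_q\Oi E=s_qE$ for $E\in\SH(2,2)$.
\item[(c)] If $Z$ has level $\leq c$, where $c\leq0$, then so does the motive $E_qZ$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Suppose $Y_{q-1}\in O(2,2)$ constructed, and let $W$ be the cofiber of $Z\to Y_{q-1}$. The bar construction filters $W$ with quotients $\Sigma^{h+1}F_{q-1}Z\wedge(\Omega Y_{q-1})^{\wedge h}$, $h\geq0$. Hence $\Si W$ is $q$-effective with $q$-th slice $\Sigma E_qZ$. Let $Y_q$ be the fiber of $Y_{q-1}\to W\to\Oi\Sigma E_qZ$. It lies in $O(2,2)$, and the canonical lift $Z\to Y_q$ has fiber $F_qZ$.

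(b) By induction on $q$ and Lemma \ref{fibrations}(c), both $E_q$ and $F_q$ preserve fiber sequences. Next, the counit induces an equivalence $s_q\Si\Oi E\to s_qE$ for $E\in\SH(2,q)$. Indeed, (R1) and Lemma \ref{fibrations}(c) prove this for suspension spectra of spaces in $O(2,q)$. These generate $\SH(2,q)$, and both sides preserve cofiber sequences and filtered colimits. By induction we get $F_{q-1}\Oi E=\Oi f_qE$ and $E_q\Oi E=s_qE$.

(c) All the spaces $D^hZ$ have level $\leq c$, by Proposition \ref{loops} and Lemma \ref{fibrations}(b). For large $h$ we have $E_qD^hZ=0$ by (R1). By (b), $E_qZ$ is then a finite iterated extension of the motives $s_q\Si D^hZ$, and Lemma \ref{tate} applies.
\end{proof}

\begin{thm}\label{tower}
There are compatible maps $X\to Y_q$ for $q\geq r$, with fibers $F_q\in O(1,q+1)$, such that $Y_r=K(\Z(r),m)$. For $q>r$, the map $Y_q\to Y_{q-1}$ is a principal fibration whose fiber is a finite product of spaces $K(A(q),a)$, with $A$ a torsion group and
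\[
q<a\leq2q-2 .
\]
If $a=2q-2$ and $q-r$ is odd, then $A$ is $2$-primary.
\end{thm}

\begin{proof}
For $m\geq5$ we apply Proposition \ref{general} to $Z=X$, with $c=-1$. For $m=3$ we apply it to $Z=\mathrm{BSL}_2$, with $c=0$, and take loop spaces. This is allowed because the bar construction on $\mathrm{SL}_2=X$ has cells $S^{4h,2h}$. Write $E_qZ=C_q(q)$.

Call a space \emph{torsion} if its homotopy sheaves over $k(\sqrt{-1})$ are torsion. Over a field that is not formally real, $X\to K(\Z(r),m)$ is a rational equivalence \cite[Theorem 5.2.1]{AFH22}. So $F_rZ$ is torsion. By induction $C_q\otimes\Q=0$ and $F_qZ$ is torsion for all $q>r$. The $\ell$-torsion of $H_a(C_q)$ is a quotient of $H_{a+1}(C_q/\ell)$. Hence $H_a(C_q)$ vanishes unless $q+2\leq a\leq2q+c-1$, which gives the stated range.

For the last assertion let $\ell$ be odd. Let $S$ be a quadric $Q_{m'}$ with $m'\geq4$, of weight $r'=\lceil m'/2\rceil$ and level $c'=m'-2r'$. By Lemma \ref{fibrations}(b), the cofiber of $DS\to S$ has level $\leq c'$. The only slice of $\tM(S)$ has weight $r'$, and $\tM(DS)$ has no slice of that weight. So $DS$ has level $\leq c'-1$. By Proposition \ref{general}, the homology of $E_qS/\ell$ in degree $2q+c'$ injects into that of $s_q\Si S/\ell$. The latter is zero when $q-r'$ is odd, by (R2). This settles the case $m\geq5$. For $m=3$, apply this to $Q_4$ and $Q_7$ and use Proposition \ref{general}(b) for the Hopf fiber sequence $Q_7\to Q_4\to\mathrm{BSL}_2$. It shows that $H_{2q}(C_q/\ell)=0$ for odd $q$.
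\end{proof}

\subsection{Convergence}
We write $r_\R$ for real realization. Realization functors preserve colimits and finite products. By the bar construction, they preserve fiber sequences with connected base.

\begin{lem}\label{convergence}
Fix $s$ and $d$. The following hold when $q$ is large in terms of $s$, $d$ and $w$.
\begin{enumerate}
\item[(a)] If $K/k$ is a field of cohomological dimension $\leq d$, then $F_q(K)$ is $s$-connected.
\item[(b)] If $k=\Q$, both of the following maps have $s$-connected fibers:
\[
\Map_*((\gm^{\wedge w})_\Q,F_q)\to\Map_*((\gm^{\wedge w})_\R,F_q)\to r_\R F_q .
\]
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat $F_qZ$, with $Z$ as in the last proof. The spaces $G=D^hF_qZ$ are Tate and torsion, and lie in $O(2+h,q)$. Their connectivity grows with $h$. It is therefore enough to prove the assertions for $\Oi E$, where $E=\Si G$, with bounds independent of $h$. The slices of $E/\ell$ are sums of motives $\F_\ell(b)[a]$ with $a>b\geq q$.

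In (a), these slices have no homotopy over $K$ in weight zero and degree $<q-d$. The claim follows from (R5), since $E_K$ is torsion.

In (b), let $K$ be $\Q$ or $\R$. The spectrum $E/\rho$ is torsion, because $M(E)\otimes\Q=0$ and $\rho$ is invertible on the minus part of $\SH(K)_\Q$. Multiplication by $\rho$ is bijective on the mod $\ell$ motivic cohomology of $K$ in degrees $\geq3$. By (R5), the map from $[S^{i+w,w},E]$ to the $\rho$-localized group is thus bijective for $i$ in a range growing with $q$. For both fields the localized group is $\pi_i(r_\R E)$ \cite{Bac18}.

It remains to see that $r_\R\Oi\Si G\to\Oi\Si r_\R G$ is highly connected. For $e\geq q$, the space $D\Sigma^eG$ is $(e+q)$-connected by (R1), and so is its realization. Compare with the classical Freudenthal theorem for $\Sigma^er_\R G$ and take $e$-fold loops. This shows that the map is bijective on homotopy groups in degrees $<q$.
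\end{proof}

From now on we fix $q_0$, large in terms of $n$. We construct the tower over the prime field and extend scalars when needed. Put
\[
F=F_{q_0},\qquad Y=Y_{q_0},\qquad \tX=\fib(X\to Y_r),\qquad \tY=\fib(Y\to Y_r).
\]
There is a fiber sequence $F\to\tX\to\tY$. The spaces $K(A(q),a)$ of Theorem \ref{tower} with $q\leq q_0$ are the \emph{layers} of $\tY$. Given $(a,q)$, we always write $a'=a-n$ and $b=q-w$, so that $\widetilde H^a(Q_{n,K},A(q))=H^{a'}(K,A(b))$. For every layer,
\begin{equation}\label{eq:bound}
a'\leq2b-1,\qquad\text{and}\quad a'\leq2b-2\ \text{ if $n$ is even}.
\end{equation}

\section{Maps between quadrics over fields}\label{sec:fields}

Let $\varepsilon$ be the morphism from the \'etale site to the Nisnevich site. We use the Beilinson--Lichtenbaum equivalence $A(q)\simeq\tau^{\leq q}R\varepsilon_*A(q)_\et$, valid for $q\geq0$ and torsion groups $A$ prime to the characteristic \cite{Voe11}.

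\subsection{\'Etale classes}\label{sec:etale}
Put $N=n+3$. On $\Z[1/\ell]$-schemes, consider the tower of locally constant \'etale sheaves of spaces
\[
P_\ell=\bigl\{\tau_{\leq N}\bigl(S^{r-1}\wedge(B\mu_{\ell^\nu})^{\wedge r}\bigr)\bigr\}_\nu .
\]
We apply functors to it termwise and then pass to the limit. Its stalk is $\tau_{\leq N}(S^m)^\wedge_\ell$. Its terms are $\A^1$-invariant, and the Kummer maps $\gm\to B\mu_{\ell^\nu}$ define a map $X\to P_\ell$. The images of $f\in\pi(X,R)$ in the groups $\pi(P_\ell,R)$, for $\ell$ invertible in $R$, are the \emph{\'etale classes} of $f$. For $R=\CC$ they are the primary components of the realization of $f$.

The Kummer maps identify the relative \'etale cohomology of $\gm$ with that of the tower $\{B\mu_{\ell^\nu}\}$. Hence the sheaf $L_\ell$ of pointed maps $Q_n\to P_\ell$ is locally constant. It comes, through the cyclotomic character, from a continuous action of $\Z_\ell^\times$ on $\Omega^n\tau_{\leq N}(S^m)^\wedge_\ell$, a space whose homotopy groups are finite $\ell$-groups.

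A unit $u$ acts on $\pi_0L_\ell=\pi_n(S^m)_{(\ell)}$ by $\alpha\mapsto u^{-w}\,(u^r\iota)\circ\alpha$. As $m$ is odd, $(d\iota)\circ\alpha=d\alpha+\binom d2[\iota,\iota]\circ H(\alpha)$, and $[\iota,\iota]\circ H(\alpha)$ has order at most $2$ \cite[Chapter XI, \S8]{Whi}. Therefore
\begin{equation}\label{eq:action}
u\text{ acts as }u^{-t}\quad\text{if $\ell$ is odd, or if $\ell=2$ and }u\equiv1\bmod4 .
\end{equation}
In particular, $N_t\alpha=0$ if and only if each primary component $\alpha_\ell$ is fixed by all these units.

Write $Z^\et$ for the \'etale sheafification of $Z$. If $Z$ is a finite principal tower of spaces $K(A(q),a)$ with $A$ torsion, then $Z^\et$ is a tower of the corresponding \'etale Eilenberg--Mac Lane sheaves. It is then $\A^1$-invariant, and constant over $\bar k$.

\begin{lem}\label{etale}
Over a perfect field $k$ of characteristic other than $\ell$, the map $X\to P_\ell$ extends to $Y$. The extension identifies the $\ell$-primary part of $\tau_{\leq N}\tY^\et$ with the fiber of the fundamental class $P_\ell\to K(\Z_\ell(r)_\et,m)$.
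\end{lem}

\begin{proof}
By the bar construction, the cofiber of $X\to Y$ lies in $O(1,q_0)$. So it has no reduced \'etale cohomology in degrees $<q_0$ with $\ell$-primary coefficients coming from $k$. Obstruction theory gives a unique extension, even with $N$ replaced by a somewhat larger integer.

For the second assertion we may assume $k=\bar k$. Let $Y'$ be the fiber of $Y\to K(\Q(r),m)$. On \'etale stalks, the base is a connected rational space acting trivially on the homology of the fiber. Thus $Y'$ and $Y$ have the same mod $\ell$ \'etale cohomology. There is a fiber sequence
\[
\tY\to Y'\to K(\Q/\Z(r),m-1).
\]
So $Y'^{\et}$ is constant, and its value $y$ is simply connected with torsion homotopy groups. By the comparison of cohomology, the $\ell$-completion of $y$ agrees with $(S^m)^\wedge_\ell$ in a range beyond $N$. Since $y$ is rationally trivial, the arithmetic square identifies $y_{(\ell)}$, in that range, with the fiber of $(S^m)^\wedge_\ell\to K(\Q_\ell,m)$. The map $y_{(\ell)}\to K(\Q_\ell/\Z_\ell,m-1)$ respects the fundamental classes, so it is the bottom Postnikov stage. Passing to its fiber proves the lemma.
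\end{proof}

The reduced \'etale cohomology of $Q_n$ vanishes in degrees $\leq m$. Hence, for any field $K/k$,
\begin{equation}\label{eq:product}
\pi(\tau_{\leq N}\tY^\et,K)=\prod_{\ell\neq\operatorname{char}k}\pi(P_\ell,K)=:\hat\pi(K).
\end{equation}
Almost all factors are zero.

\subsection{Finite fields and number fields}

\begin{prop}\label{fields}
\begin{enumerate}
\item[(a)] If $k$ is finite or a totally imaginary number field, then $\pi(\tX,k)$ is a torsion group that surjects onto $\hat\pi(k)$.
\item[(b)] The map $\pi(\tX,\Q)\to\pi(\tX,\R)\times_{\hat\pi(\R)}\hat\pi(\Q)$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
Apply $\Map_*(\gm^{\wedge w},-)$, whose $\pi_j$ is $\pi(-,k)$, to the maps
\[
\tX\to\tY\to\tY^\et\to\tau_{\leq N}\tY^\et .
\]
For (a), it suffices to show that each of the three fibers has trivial $\pi_{j-1}$. For the first map we use Lemma \ref{convergence}(a), since $[S^{i+w,w},F]$ embeds in $\pi_iF(k(t_1,\dots,t_w))$. This also gives $\pi(\tX,k)=\pi(\tY,k)$, which is torsion. For the third map we use $\operatorname{cd}k\leq2$.

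For the second map it suffices to consider one layer. The group in question is then $H^{a'}$ of the complex $\mathcal C(k)$, where
\[
\mathcal C(K)=\tau^{>b}R\Gamma_\et(K,A(b)).
\]
If $b\geq2$, then $\mathcal C(k)=0$. If $b\leq1$, then $a'\leq b$ by \eqref{eq:bound}. In both cases the group vanishes.

For (b), we replace each fiber by the fiber of the restriction from $\Q$ to $\R$. Again it suffices that $\pi_{j-1}$ vanishes in the three cases. The first is Lemma \ref{convergence}(b). For the other two, recall Tate's theorem that the restriction from $\Q$ to $\R$ is bijective on Galois cohomology with torsion coefficients in degrees $\geq3$. This handles the truncation. It also shows that $\mathcal C(\Q)\simeq\mathcal C(\R)$ when $b\geq2$. When $b\leq1$, the fiber of $\mathcal C(\Q)\to\mathcal C(\R)$ is concentrated in degrees $>b\geq a'$.
\end{proof}

\subsection{The real numbers}
Let $\Rea$ be the realization functor from motivic spaces over $\R$ to $C_2$-spaces. Its fixed points are given by $r_\R$, and $\Rea S^{i+w,w}=S^{i+w\sigma}$, where $\sigma$ is the sign representation.

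\begin{prop}\label{real}
Every class in $\pi_n(S^m)$ that has a conjugation-equivariant representative is the realization of an element of $\pi(\tX,\R)$.
\end{prop}

\begin{proof}
Call $Z$ \emph{good} if
\[
\theta_i\colon[S^{i+w,w},Z]\to[S^{i+w\sigma},\Rea Z]^{C_2}
\]
is surjective for $i=j$ and injective for $i=j-1$. This says that the fiber of the corresponding map of mapping spaces has trivial $\pi_{j-1}$. Goodness is therefore stable under fiber extensions with connected base.

Let $Z=K(A(q),a)$ with $A$ torsion and $q\leq a\leq2q-2$. By the Beilinson--Lichtenbaum equivalence, $Z_\CC$ is constant for the \'etale topology and $Z$ is constant for the real \'etale topology. Complex and real realization invert the respective local equivalences, by descent for hypercovers consisting of local homeomorphisms \cite{DI}. So the underlying space of $\Rea Z$ is the space of sections $Z(\CC)=K(A,a)$. Its fixed points are $Z(\R)$, the $(a-q)$-connective cover of the homotopy fixed points.

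The sphere $S^{w\sigma}$ is obtained from $S^0$ by attaching free cells of dimension $\leq w$. Hence the target of $\theta_i$ injects into the Borel group $H^{a-w-i}(C_2,A(b))$ for $i\geq a-q$, and it vanishes for $i<a-q$ provided $b\geq0$. If $b\geq0$, the source maps bijectively to that Borel group for $i\geq a-q$ and vanishes otherwise. So $\theta_i$ is bijective. If $b<0$, the source is zero. Also $j>a-q$ and $a'<0$, so the target of $\theta_j$ is zero. Thus $Z$ is good, and so is $\tY$.

The underlying space of $\Rea F$ is $q_0$-connected. For $F$, the target of $\theta_i$ is therefore $\pi_i(r_\R F)$ in the relevant range. By Lemma \ref{convergence}(b), $F$ is good. Consequently $\tX$ is good.

An equivariant map $Q_n(\CC)\to X(\CC)$ can be made pointed, as $X(\R)$ is connected. It remains to lift it to $\Rea\tX$. The obstruction lies in $[S^{j+w\sigma},\Rea Y_r]^{C_2}$. By the transfer, multiplication by $2$ on $Y_r=K(\Z(r),m)$ factors through the Weil restriction of $(Y_r)_\CC$. Realization takes Weil restriction to coinduction, as one checks on affine schemes and extends by sifted colimits. Since $(Y_r)_\CC$ realizes to $K(\Z,m)$ \cite{Voe10} and $n>m$, the obstruction is killed by $2$. It thus comes from $K(\Z/2(r),m-1)$. This space is good and the source of its $\theta_j$ is zero, so the obstruction vanishes.
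\end{proof}

\section{Exotic maps over the integers}\label{sec:integers}

\subsection{The punctured tube}
Let $V$ be the henselization of the ring of integers of a number field at a finite place. Let $K$ be its fraction field, so that $\operatorname{cd}K=2$, and let $\kappa$ be its residue field, of characteristic $p$. Put $U=Q_{n,V}$, with inclusions $i\colon U_\kappa\to U$ and $g\colon U_K\to U$. For a pointed motivic space $Z$ over $K$ we define, using small Nisnevich sites,
\[
T(Z)=\fib\bigl(\Gamma(U_\kappa,i^*g_*Z)\to Z(K)\bigr),
\]
where the map is evaluation at the base point. The functor $T$ preserves finite limits, and there is a restriction map $\pi(Z,K)\to\pi_0T(Z)$. We write $H^a_T(A(q))=\pi_0T(K(A(q),a))$, and we use the same notation for \'etale coefficients.

\begin{lem}\label{tube}
\begin{enumerate}
\item[(a)] If $A$ is a torsion group prime to $p$, then $H^{a'}(K,A(b))\to H^a_T(A(q))$ is bijective for all $a$ and $q$. The same holds in \'etale cohomology, for every torsion Galois module prime to $p$.
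\item[(b)] If $A$ is $p$-primary and $q<a\leq2q-2$, then $H^a_T(A(q))=0$ unless $n$ is odd and $(a,q)=(n+1,w+1)$. In that case the group is $A$, and the restriction map from $H^1(K,A(1))=K^\times\otimes A$ is given by the valuation.
\end{enumerate}
\end{lem}

\begin{proof}
The cycle complexes on $U$ fit into a localization triangle
\[
A(q)_U\to Rg_*A(q)\to i_*A(q-1)[-1],
\]
whose terms are concentrated in degrees $\leq q$. If $A$ is prime to $p$, the Beilinson--Lichtenbaum equivalence holds on $U$. These facts are proved in \cite{Gei}.

In (a) it follows that $i^*A(q)_U=A(q)_{U_\kappa}$, and that $V$ and $\kappa$ have the same motivic cohomology with coefficients in $A$. The same then holds for the motivic spheres $U$ and $U_\kappa$, and the five lemma applies. The \'etale statement follows from smooth base change, which identifies $i^*Rg_*$ with the cohomology of the inertia group.

For (b), first let $A=\Z/p$. Put $\mathcal G=\tau^{\leq q}i^*Rg_*\mu_p^{\otimes q}$, computed on \'etale sites. Then $i^*Rg_*\Z/p(q)=\tau^{\leq q}R\varepsilon_*\mathcal G$. By \cite[Corollary 1.4.1]{BK}, there is a surjection
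\[
\mathcal H^q(\mathcal G)\to\mathcal N:=\Omega^q_{\log}\oplus\Omega^{q-1}_{\log}
\]
whose kernel has a finite filtration with quotients coherent over a Frobenius twist of $U_\kappa$. Let $\mathcal K$ be the fiber of $\mathcal G\to\mathcal N[-q]$. On an affine scheme of characteristic $p$, a $p$-torsion \'etale sheaf has no cohomology above degree $1$, and a coherent sheaf has none above degree $0$. So $R\Gamma_\et(W,\mathcal K)$ lies in degrees $\leq q$ for every affine $W$ \'etale over $U_\kappa$. This gives a triangle
\[
R\varepsilon_*\mathcal K\to i^*Rg_*\Z/p(q)\to\varepsilon_*\mathcal N[-q].
\]
As $U_\kappa$ is affine, for $a>q$ we obtain
\[
H^a_T(\Z/p(q))=H^{a-q}_{\mathrm{Nis}}(U_\kappa,\mathcal N)=H^{a'}(\kappa,\Z/p(b))\oplus H^{a'-1}(\kappa,\Z/p(b-1)),
\]
using $\Z/p(q)=\Omega^q_{\log}[-q]$ in characteristic $p$ \cite{GL}. This group is $\Z/p$ if $(a',b)$ is $(0,0)$ or $(1,1)$, and is zero otherwise. The bound $a\leq2q-2$ gives \eqref{eq:bound}, which excludes the first pair, and also the second if $n$ is even.

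In the remaining case, the localization triangle gives a residue map
\[
H^{n+1}_T(A(w+1))\to\widetilde H^n(U_\kappa,A(w))=A,
\]
whose composite with restriction is the valuation. It is thus surjective, and hence bijective for $A=\Z/p$. Both assertions of (b) extend to all $A$ by d\'evissage and filtered colimits.
\end{proof}

Since $\tY$ is a connected nilpotent space with torsion homotopy sheaves, $\tY=\tY_{(p)}\times\tY[1/p]$. The \emph{$p$-part} of an element of $\pi_0T(\tX)$ or of $\pi(\tX,K)$ is its image in $\pi_0T(\tY_{(p)})$. For odd $n$, let $\delta_d$ be a pointed endomorphism of the $\Z$-scheme $Q_n$ representing $d$ times the identity.

\begin{lem}\label{ppart}
Let $x\in\pi_0T(\tX)$. If $n$ is even, or if $p$ is odd and $t$ is even, the $p$-part of $x$ is trivial. In the other cases there is $\nu$ such that the $p$-part becomes trivial after composition with $\delta_d$ whenever $p^\nu\mid d$, and also after any finite extension of $K$ whose ramification index is divisible by $p^\nu$.
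\end{lem}

\begin{proof}
By Lemma \ref{tube}(b), the functor $\pi_0T$ vanishes on all layers of $\tY_{(p)}$, except possibly one with $n$ odd, $q=w+1$ and $a=2q-2$. For this layer $q-r=t+1$. So the last assertion of Theorem \ref{tower} excludes it when $p$ is odd and $t$ is even. In general, the image of $x$ at stage $w+1$ of the tower comes from an element $y$ of the $p$-primary group $A$, and the $p$-part is trivial if $y=0$. By Lemma \ref{tube}(b), the two operations multiply $y$ by $d$ and by the ramification index, respectively.
\end{proof}

\subsection{Removing one prime from the denominators}

\begin{prop}\label{extend}
Let $f\in\pi(\tX,K)$ have trivial $p$-part. Suppose that for each $\ell\neq p$ the \'etale class of $f$ extends to some $e_\ell\in\pi(P_\ell,V)$. Then the image of $f$ in $\pi(X,K)$ comes from $\pi(X,V)$.
\end{prop}

\begin{proof}
We first construct a map near the special fiber. By Proposition \ref{fields}(a), a torsion element of $\pi(X,\kappa)[1/p]$ has \'etale classes $e_\ell|_\kappa$. We represent it by a pointed morphism $\bar f\colon U_\kappa\to X$ whose class has finite order $d_0$ prime to $p$. Let $B$ be the localization of $V[Q_n]$ at the functions that are congruent to $1$ on the special fiber. Lift the coordinates $x_h,y_h$ of $\bar f$ to $B$, keeping the required values at the base point. Dividing the $y_h$ by the unit $\sum x_hy_h$ gives a pointed morphism $f'\colon\operatorname{Spec}B\to X$ lifting $\bar f$. It defines an element of $\pi_0T(X)$.

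We claim that this element lifts to $\pi_0T(\tX)$. The obstruction is the class $f'^*\iota\in H^m_T(\Z(r))$, where $\iota$ is the fundamental class. By Suslin's theorem \cite{Sus}, there is a morphism $\beta\colon X\to\mathrm{SL}_r$ over $\Z$ with first row $(x_1,x_2,x_3^2,\dots,x_r^{r-1})$. The primitive class in $H^m(\mathrm{SL},\Z(r))$ obtained by suspending $c_r$ pulls back along $\beta$ to $\pm(r-1)!\,\iota$. The map $SK_1(B)\to SK_1(U_\kappa)$ is injective, because the ideal of $U_\kappa$ lies in the Jacobson radical of $B$. So $d_0$ kills the class of $\beta f'$, and $d_0(r-1)!$ kills $f'^*\iota$. On the other hand, the $\ell$-torsion of $H^m_T(\Z(r))$ is a quotient of $H^{m-1}_T(\Z/\ell(r))$. By Lemma \ref{tube}, this group vanishes for $\ell\neq p$, and also for $\ell=p$ if $r\geq3$. If $r=2$, then $d_0(r-1)!$ is prime to $p$. The claim follows.

Choose a lift $f''\in\pi_0T(\tX)$. By Lemma \ref{ppart} we may assume that its $p$-part is trivial. Indeed, if $n$ is odd we compose $\bar f$, $f'$ and $f''$ with $\delta_d$, where $d$ is divisible by a large power of $p$ and is congruent to $1$ modulo $d_0$. This does not change the class of $\bar f$.

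Next we show that $f$ and $f''$ agree in $\pi_0T(\tX)$. For $\ell\neq p$, the sections of $i^*P_\ell$ over $U_\kappa$ are the maps $U_\kappa\to P_\ell$. So $e_\ell$ and $f'$ define homotopic pointed sections of $i^*P_\ell$. Consequently $f$ and $f''$ agree in $\pi_0T(P_\ell)$. Consider the maps
\[
\pi_0T(\tY[1/p])\to\pi_0T(\tY[1/p]^\et)\to\prod_{\ell\neq p}\pi_0T(P_\ell).
\]
By Lemma \ref{tube}(a), the \'etale groups $H^*_T$ are concentrated in degrees $n$, $n+1$ and $n+2$. The second map is therefore bijective, by Lemma \ref{etale}.

For a layer of $\tY[1/p]$, the map from motivic to \'etale $H^s_T(A(q))$ is injective for all $s$ and bijective for $s\leq a$. This follows from Lemma \ref{tube}(a), the bound \eqref{eq:bound} and $\operatorname{cd}K=2$. Thus $T$ takes the map $K(A(q),a+1)\to K(A(q),a+1)^\et$ to an inclusion of components. Such inclusions are stable under limits, so the first map is injective by induction up the tower.

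Both $p$-parts are trivial, so $f$ and $f''$ agree in $\pi_0T(\tY)$. The function fields of schemes \'etale over $U_K$ have cohomological dimension $\leq n+2$, and homotopy sheaves are unramified. By Lemma \ref{convergence}(a), the map $\tX\to\tY$ is highly connected on the small site of $U_K$. The functors $g_*$ and $\Gamma(U_\kappa,-)$ each lower connectivity by at most $n$, and $i^*$ preserves it. Hence $\pi_0T(\tX)=\pi_0T(\tY)$, and $f$ agrees with $f''$.

Finally, let $\mathcal X$ be the motivic localization of $X$ over $V$, restricted to the small Nisnevich site of $U$. The gluing formula
\[
\mathcal X\simeq g_*g^*\mathcal X\times_{i_*i^*g_*g^*\mathcal X}i_*i^*\mathcal X
\]
holds, as one checks on stalks. Our maps $f$ and $f'$ give pointed sections of the two factors that agree in $\pi_0T(X)$. They glue to an element of $\pi(X,V)$ extending $f$.
\end{proof}

Let $R$ be a localization of the ring of integers of a number field $k$. An element of $\pi(X,k)$ is defined over $R[1/M]$ for some $M$. By continuity and Nisnevich descent, it comes from $\pi(X,R)$ as soon as it extends over the henselization at each of the finitely many primes of $R$ dividing $M$. We call these the \emph{bad primes}.

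\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (i) implies (ii). A morphism over $\Q$ commutes with conjugation, and its \'etale classes are Galois invariant. The cyclotomic character of $\Q$ is surjective, so (ii) implies (iii) by \eqref{eq:action}.

Assume (iii). By Proposition \ref{real}, $\alpha$ is the realization of some $f_\R\in\pi(\tX,\R)$. In particular $\alpha$ is fixed by conjugation. Together with \eqref{eq:action}, this shows that $\alpha_\ell$ is fixed by all of $\Z_\ell^\times$ for every $\ell$. We claim that the \'etale class of $f_\R$ extends to some $e_\ell\in\pi(P_\ell,\Z[1/\ell])$.

If $\ell$ is odd, then $\operatorname{cd}_\ell\Z_\ell^\times=1$. So the fixed component $\alpha_\ell$ lifts to a homotopy fixed point, which defines $e_\ell$. It agrees with $f_\R$ over $\R$, because $\pi(P_\ell,\R)$ injects into $\pi(P_\ell,\CC)$.

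If $\ell=2$, we use that the real place and the prime $3$ define a map from $\R\mathrm P^\infty\vee S^1$ to the \'etale homotopy type of $\Z[1/2]$ which is an isomorphism on mod $2$ cohomology \cite{DF}. The homotopy sheaves of the loop space $L_2$ are iterated extensions of the constant sheaf $\Z/2$, since $\Z_2^\times$ is a pro-$2$-group. Hence
\[
L_2(\Z[1/2])\simeq L_2(\R)\times_{L_2(\CC)}L_2(\F_3).
\]
The component $\alpha_2$ is fixed by Frobenius, so it lifts to $L_2(\F_3)$. This gives $e_2$.

By Proposition \ref{fields}(b), there is $f\in\pi(\tX,\Q)$ with \'etale classes $e_\ell|_\Q$. Its realization is $\alpha$. At each prime $p$, its \'etale classes for $\ell\neq p$ extend over the henselization. If $n$ is even, Lemma \ref{ppart} and Proposition \ref{extend} apply at every bad prime, and $\alpha$ is defined over $\Z$.

Suppose $n$ is odd, and let $d_0$ be the order of $\alpha$. Choose $d\equiv1\bmod d_0$ divisible by a large power of each bad prime not dividing $d_0$, and replace $f$ by $df=f\circ\delta_d$. This preserves $\alpha$, creates no new bad primes, and makes the $p$-part trivial at those primes. If an odd prime $p$ divides $d_0$, then $N_t\alpha=0$ forces $t$ to be even, so the $p$-part is trivial by Lemma \ref{ppart}. Proposition \ref{extend} now applies at every bad prime, except possibly at $2$ when $d_0$ is even.
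\end{proof}

\begin{proof}[Proof of Theorem \ref{cyclo}]
Let $d$ be the order of $\alpha$, let $\zeta$ have order $4d$, and put $k=\Q(\zeta)$. For $\ell\mid d$, the cyclotomic character of $k$ has image $1+4d\Z_\ell\cong\Z_\ell$. This group fixes $\alpha_\ell$ by \eqref{eq:action} and has cohomological dimension $1$. So $\alpha_\ell$ comes from some $e_\ell\in\pi(P_\ell,\Z[\zeta,1/\ell])$. For the other primes put $e_\ell=0$. Proposition \ref{fields}(a) gives $f\in\pi(\tX,k)$ with these \'etale classes.

If $n$ is even, Lemma \ref{ppart} and Proposition \ref{extend} show that $f$ extends over $\Z[\zeta]$. If $n$ is odd, we first adjoin a root of unity of large $p$-power order for each $p$ below a bad prime. The ramification indices at the bad primes become highly divisible by $p$, so the same two results apply.
\end{proof}

\subsection{Examples}\label{sec:examples}
The Hopf map $(z_1,z_2)\mapsto[z_1:z_2]$ commutes with $z_2\mapsto-z_2$, so it is an equivariant map $S^{1+2\sigma}\to S^{2\sigma}$. Its suspensions give equivariant maps $S^{r+r\sigma}\to S^{r-1+r\sigma}$. Here $t=0$, so the generator of $\pi_{m+1}(S^m)$ is defined over $\Z$. For $m=3$ this is the class of the exotic Hopf maps of \cite{FH}.

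For $\pi_6(S^3)=\Z/12$ we have $t=1$, and conjugation acts by $-1$. The element of order two is a composite $Q_6\to Q_5\to Q_4\to Q_3$ of equivariant suspended Hopf maps. It is therefore the only nonzero class of this group that is defined over $\Z$.

Let $\alpha\neq0$ have odd order, with $N_t\alpha=0$. Then $t$ is even, and conjugation acts trivially on the odd torsion. Collapsing onto two conjugate discs gives an equivariant map $S^{j+w\sigma}\to(C_2)_+\wedge S^n$. Its composite with the equivariant extension of $\alpha/2$ represents $\alpha$. So \emph{a class of odd order is defined over $\Z$ if and only if its order divides $N_t$}.

For example, let $p$ be an odd prime. The $p$-primary torsion of $\pi_n(S^3)$ is killed by $p$ \cite{Sel}. If $n\equiv3$ or $4$ modulo $2p-2$, all of it is defined over $\Z$. Otherwise none of its nonzero elements is defined over $\Q$. Thus the elements of order $3$ in $\pi_{16}(S^3)$ come from matrices in $\mathrm{SL}_2(\Z[Q_{16}])$. By contrast, \eqref{eq:action} shows that any number field over which $\alpha_1\in\pi_{2p}(S^3)$ is defined contains the $p$-th roots of unity. In particular, no single number ring suffices in Theorem \ref{cyclo}.

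\begin{thebibliography}{99}\footnotesize
\bibitem{ABH23} A. Asok, T. Bachmann, M. J. Hopkins, On $\mathbb P^1$-stabilization in unstable motivic homotopy theory, arXiv:2306.04631.
\bibitem{ABH26} A. Asok, T. Bachmann, M. J. Hopkins, Algebraic vs. analytic: a survey, arXiv:2607.26190.
\bibitem{ADF} A. Asok, B. Doran, J. Fasel, Smooth models of motivic spheres and the clutching construction, IMRN (2017).
\bibitem{AFH20} A. Asok, J. Fasel, M. J. Hopkins, Algebraic vector bundles and $p$-local $\A^1$-homotopy theory, arXiv:2008.03363.
\bibitem{AFH22} A. Asok, J. Fasel, M. J. Hopkins, Localization and nilpotent spaces in $\A^1$-homotopy theory, Compos. Math. 158 (2022).
\bibitem{AHW} A. Asok, M. Hoyois, M. Wendt, Affine representability results in $\A^1$-homotopy theory II, Geom. Topol. 22 (2018).
\bibitem{Bac17} T. Bachmann, The generalized slices of Hermitian $K$-theory, J. Topol. 10 (2017).
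\bibitem{Bac18} T. Bachmann, Motivic and real \'etale stable homotopy theory, Compos. Math. 154 (2018).
\bibitem{BEH} T. Bachmann, E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, On the infinite loop spaces of algebraic cobordism and the motivic sphere, \'Epijournal G\'eom. Alg\'ebrique 5 (2021).
\bibitem{BEO} T. Bachmann, E. Elmanto, P. A. {\O}stv{\ae}r, On \'etale motivic spectra and Voevodsky's convergence conjecture, arXiv:2003.04006.
\bibitem{BO} T. Bachmann, P. A. {\O}stv{\ae}r, Topological models for stable motivic invariants of regular number rings, Forum Math. Sigma 10 (2022).
\bibitem{BK} S. Bloch, K. Kato, $p$-adic \'etale cohomology, Publ. Math. IH\'ES 63 (1986).
\bibitem{DI} D. Dugger, D. Isaksen, Topological hypercovers and $\A^1$-realizations, Math. Z. 246 (2004).
\bibitem{DF} W. Dwyer, E. Friedlander, Topological models for arithmetic, Topology 33 (1994).
\bibitem{EHK} E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, Motivic infinite loop spaces, Camb. J. Math. 9 (2021).
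\bibitem{FH} J. Fasel, W. Hornslien, Exotic Hopf maps, weight shifting and applications to vector bundles, arXiv:2604.12541.
\bibitem{Gei} T. Geisser, Motivic cohomology over Dedekind rings, Math. Z. 248 (2004).
\bibitem{GL} T. Geisser, M. Levine, The $K$-theory of fields in characteristic $p$, Invent. Math. 139 (2000).
\bibitem{HO} J. Heller, K. Ormsby, Galois equivariance and stable motivic homotopy theory, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{HKO} M. Hoyois, S. Kelly, P. A. {\O}stv{\ae}r, The motivic Steenrod algebra in positive characteristic, J. Eur. Math. Soc. 19 (2017).
\bibitem{Lev07} M. Levine, Motivic tubular neighborhoods, Doc. Math. 12 (2007).
\bibitem{Lev14} M. Levine, A comparison of motivic and classical stable homotopy theories, J. Topol. 7 (2014).
\bibitem{Mor} F. Morel, The stable $\A^1$-connectivity theorems, $K$-Theory 35 (2005).
\bibitem{RSO} O. R\"ondigs, M. Spitzweck, P. A. {\O}stv{\ae}r, The first stable homotopy groups of motivic spheres, Ann. of Math. 189 (2019).
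\bibitem{Sel} P. Selick, Odd primary torsion in $\pi_k(S^3)$, Topology 17 (1978).
\bibitem{Sul} D. Sullivan, Genetics of homotopy theory and the Adams conjecture, Ann. of Math. 100 (1974).
\bibitem{Sus} A. Suslin, On stably free modules, Mat. Sb. 102 (1977).
\bibitem{Tur} F.-J. Turiel, Complex polynomial representation of $\pi_{n+1}(S^n)$ and $\pi_{n+2}(S^n)$, arXiv:math/0702324.
\bibitem{Voe10} V. Voevodsky, Motivic Eilenberg--MacLane spaces, Publ. Math. IH\'ES 112 (2010).
\bibitem{Voe11} V. Voevodsky, On motivic cohomology with $\Z/l$-coefficients, Ann. of Math. 174 (2011).
\bibitem{Whi} G. W. Whitehead, \emph{Elements of homotopy theory}, Springer, 1978.
\bibitem{Wood} R. Wood, Polynomial maps of affine quadrics, Bull. London Math. Soc. 25 (1993).
\end{thebibliography}
\end{document}
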